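# Counting the Regions of a Hyperplane Arrangement up to a Simply Exponential Factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Counting the regions cut out by $m$ hyperplanes in $\mathbb R^d$ is #P-hard, and the known approximation algorithms for matroid bases can miss this count by a factor $m^{\Omega(d)}$. We give a product formula that determines the number of regions of every arrangement within a factor $5^d$. The formula is computable in deterministic polynomial time. Its factors are the densities of successively collapsed flats. The same densities determine the number of bounded regions, and each Betti number of a complex arrangement complement, up to simply exponential factors. The analytic input is an objective with a log-determinant penalty, whose minimizer limits the number of points lost in a projection. No genericity or regularity condition is imposed. The error cannot be subexponential for any formula based on these densities, and the formula fails in positive characteristic.

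**Keywords:** Hyperplane arrangements, approximate counting, Tutte polynomial, broken circuits, radial isotropic position.

## 1. Introduction

Many counting problems ask for the number of regions of a hyperplane arrangement. Examples are the linearly separable labelings of a data set, the vertices of a zonotope, and the acyclic orientations of a graph. In general position, the answer is a sum of binomial coefficients (Cover, 1965). For arbitrary arrangements of growing dimension, there are three difficulties.

First, exact counting is #P-hard, already for graphs (Linial, 1986). Second, the number of bases of the underlying matroid can be approximated, but it is a poor proxy. A pencil of $\ell$ hyperplanes has $\binom{\ell}{2}$ bases and only $2\ell$ regions, and this discrepancy multiplies over products of pencils. Third, the natural recursion restricts the arrangement to one of its hyperplanes. Distinct hyperplanes can coincide after restriction, and these losses accumulate over $d$ steps.

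We handle these difficulties with a *density profile*. Regard the hyperplanes as points spanning a projective space of dimension $n\le d$, and define the density of a flat $W$ by

$$
\lambda(W)=\frac{|W|-1}{\dim W}.
$$

Choose a densest flat, record its density $\dim W$ times, and collapse it to a point by a generic projection. Repeating this produces numbers $\lambda_1\ge\dots\ge\lambda_n\ge1$. We prove that the number $R$ of regions of a central arrangement satisfies

$$
9^{1-n}\,\lambda_1\cdots\lambda_n\;\le\;\frac R2\;\le\;e^{n}\,\lambda_1\cdots\lambda_n .
$$

The paper has three main results. The first is this estimate, whose constants do not depend on the number of hyperplanes or on how they meet. The second is a deterministic polynomial-time $5^d$-approximation algorithm for the number of regions. To our knowledge, no polynomial-time $C^d$-approximation for general arrangements was known, even with randomization. The third extends the estimate to Betti numbers and bounded regions. In particular, the Poincaré polynomial of the projective complement of any complex arrangement agrees with $\prod_i(1+\lambda_i t)$ up to a factor $C^j$ in the coefficient of $t^j$.

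**Related literature.** The number of regions is the Tutte evaluation $T(2,0)$ (Zaslavsky, 1975). Its approximation is a long-standing problem (Welsh, 1993). For graphs, there are approximation schemes in the dense case (Alon, Frieze, and Welsh, 1995) and at large girth (Bordewich, 2004). Vertex degrees determine the count within a simply exponential factor (Kahale and Schulman, 1996), with a better constant than ours. These results do not cover general arrangements.

For matroid bases, Anari, Oveis Gharan, and Vinzant (2018) give a deterministic simply exponential approximation, and Anari, Liu, Oveis Gharan, and Vinzant (2019) give a randomized approximation scheme. Abdolazimi, Lindberg, and Oveis Gharan (2023) identify obstacles to carrying such methods over to the broken-circuit complex, which is the object that counts regions.

The closest structural results are the higher-dimensional versions of Beck's (1983) theorem by Lund (2018) and Do (2020). They estimate the number of flats spanned by a point set through its coverings by flats of small total dimension. Their dimension is fixed, and their constants depend on it. We use a related covering functional, count regions, and obtain simply exponential dependence on the dimension.

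Several of our tools are known. The density profile is an instance of the principal sequence of partitions of Narayanan (1991). Our two recursions are in the spirit of Brylawski and Oxley (1981) and Fukuda, Saito, and Tamura (1991). Radial isotropic position is due to Barthe (1998) and Forster (2002). The incidence inequality that we derive from it is due to Langer (2003) in the plane and to de Borbon and Panov (2024) in general. For the proof by tight frames, see de Borbon and Panov (2025), and for related rank bounds, Dvir, Saraf, and Wigderson (2014). We include proofs of these tools. The new step is the induction that combines them at a constant cost per dimension.

**Outline of the paper.** Section 2 introduces configurations and broken circuits. Section 3 defines the density profile. Section 4 states the approximation results, and Section 5 examines their sharpness. Section 6 concludes. All proofs are in Appendix A.

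## 2. Configurations and Counting Foundation

### 2.1 Configurations and Special Cases

A *configuration* $M$ is a set $E$ of $m$ distinct points spanning a complex projective space of dimension $n$. Represent each point $p$ by a vector $v_p\in\mathbb C^{n+1}$. For $S\subseteq E$, let $\langle S\rangle$ be the linear span of these vectors. For nonempty $S$, write $\dim S$ for its projective dimension, which is its rank minus one.

A *flat* is a nonempty set of the form $\{p\in E:v_p\in\langle S\rangle\}$. It is *proper* if it differs from $E$, and it is a *line* if it has dimension one. We write $M|W$ for the configuration formed by a flat $W$. We write $M/p$ for the projection from $p$, with coincident images identified. The points of $M/p$ correspond to the lines through $p$.

Two kinds of real arrangement fit this framework.

1) *Central arrangements.* The normals of distinct linear hyperplanes in $\mathbb R^d$ form a configuration with $n\le d-1$.

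2) *Affine arrangements.* Homogenizing the equations and adding the hyperplane at infinity gives a central arrangement with $n\le d$. It has exactly twice as many regions as the affine one.

We assume $n\ge1$, since the case $n=0$ is trivial.

### 2.2 Broken Circuits

Fix a total order on $E$, and write $S_{>q}=\{s\in S:s>q\}$. A set $S$ is an *NBC set* (it contains no broken circuit) if

$$
v_q\notin\langle S_{>q}\rangle\qquad\text{for every }q\in E. \tag{2.1}
$$

NBC sets are linearly independent. An NBC set of size $n+1$ is an *NBC basis*, and it must contain the first point of $E$. Adding or removing the first point preserves (2.1).

Let $b_j(M)$ count the NBC sets of size $j$ that avoid the first point, and put

$$
\mu(M)=b_n(M),\qquad R(M)=2\sum_{j=0}^n b_j(M).
$$

Thus $\mu$ counts NBC bases, and $R$ counts all NBC sets.

We use the following classical facts (Zaslavsky, 1975; Björner, 1992; Orlik and Terao, 1992). The numbers $b_j$ do not depend on the order. They are the Betti numbers of the complement of the corresponding hyperplanes in complex projective space. In terms of the Tutte polynomial, $\mu=T(1,0)$ and $R=T(2,0)$. For a real central arrangement, $R$ is the number of regions.

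## 3. The Density Profile

### 3.1 Collapsing a Flat

Let $W$ be a flat of dimension $j\ge1$. Choose a linear hyperplane $H$ of $\langle W\rangle$ that contains none of the nonzero subspaces $\langle S\rangle\cap\langle W\rangle$, $S\subseteq E$. Let $\pi$ be the projection along $H$. Its image is the *collapse* $M_W$, which has dimension $n-j$.

All of $W$ maps to one point, denoted $*$. The other points have distinct images, different from $*$. Indeed, if $q,q'\notin W$, then $\langle q,q'\rangle\cap\langle W\rangle$ has linear dimension at most one, so it meets $H$ only in zero. The choice of $H$ also gives two properties:

- **(P1)** If $S\supseteq W$, then $\dim\pi(S)=\dim S-j$.
- **(P2)** If $*$ is not in the span of $\pi(S)$, then $\langle S\rangle\cap\langle W\rangle=0$ and $\dim\pi(S)=\dim S$.

For a flat of positive dimension, put $\lambda(W)=(|W|-1)/\dim W$. This is at least one.

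The *density profile* of $M$ is defined recursively. Take a flat $W$ of maximum density, list $\lambda(W)$ a total of $\dim W$ times, and append the profile of $M_W$. A single point has the empty profile. Write $\lambda_1,\dots,\lambda_n$ for the result, and set

$$
\Lambda(M)=\lambda_1\cdots\lambda_n .
$$

We call $M$ *balanced* if $E$ itself has maximum density. In that case $\Lambda(M)=((m-1)/n)^n$.

### 3.2 Variational Form

For a partition $\mathcal P$ of $E$ into nonempty blocks and $t\in[0,1]$, define

$$
c_t(\mathcal P)=\sum_{S\in\mathcal P}\dim S+t(|\mathcal P|-1),\qquad
\phi_M(t)=\min_{\mathcal P}c_t(\mathcal P).
$$

The function $\phi_M$ is concave, and $\phi_M(0)=0$.

**Proposition 3.1.** *The profile satisfies $\lambda_1\ge\dots\ge\lambda_n\ge1$ and*

$$
\phi_M(t)=\sum_{i=1}^n\min\{1,t\lambda_i\}. \tag{3.1}
$$

*It is therefore independent of all choices, and*

$$
n+\ln\Lambda(M)=\int_0^1\phi_M(t)\,\frac{dt}{t}. \tag{3.2}
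$$

The variational form also controls the collapse of a flat that is not densest.

**Corollary 3.1.** *For every flat $W$ of dimension $j\ge1$, we have $\Lambda(M_W)\ge\Lambda(M)/\lambda_1^{\,j}$.*

## 4. Approximation Theory

### 4.1 Two Recursions

The lower bound uses two ways of reducing the dimension.

**Lemma 4.1.** *Let $M$ have dimension $n\ge2$.*

*(i) For every proper flat $W$ of positive dimension, $\mu(M)\ge\mu(M|W)\,\mu(M_W)$.*

*(ii) We have $\displaystyle\mu(M)\ge\frac{m-1}{n}\cdot\frac1m\sum_{p\in E}\mu(M/p)$.*

Part (i) uses a generic projection, which identifies no points outside $W$. It is effective when $W$ is dense. Part (ii) applies when there is no such flat, but it projects from the given points and can identify many others. The next result bounds that loss.

### 4.2 Existence of an Isotropic Position

For positive definite Hermitian $Q$, consider the penalized objective

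$$
\Psi(Q)=\sum_{p\in E}\ln(v_p^*Qv_p)-\frac{m}{n+1}\ln\det Q. \tag{4.1}
$$

Let $m_p$ be the number of points of $M/p$.

**Lemma 4.2.** *Suppose that $M$ is balanced, $n\ge2$, and $m>n+1$. Then $\Psi$ attains its minimum, and*

$$
\frac1m\sum_{p\in E}\frac{m_p-1}{n-1}\;\ge\;\frac{m}{n+1}. \tag{4.2}
$$

Thus an average projection retains at least the fraction $n/(n+1)$ of the density. The density enters $\Lambda$ to a power of about $n$, so this loss costs only a constant factor. Lemma 4.2 is where characteristic zero is essential.

### 4.3 Main Bounds

**Theorem 1.** *Every configuration of dimension $n\ge1$ satisfies*

$$
9^{1-n}\Lambda(M)\;\le\;\mu(M)\;\le\;\tfrac12R(M)\;\le\;e^n\Lambda(M).
$$

The lower bound separates two cases. If some proper flat is nearly as dense as the densest flat, we collapse it. Otherwise all proper flats are sparse by a definite margin. That margin keeps enough of the projections $M/p$ balanced for Lemma 4.2 to apply on average.

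**Theorem 2.** *Given a rank oracle for $M$, the density profile can be computed in deterministic time polynomial in $m$. The estimate $\widehat R=2(11/20)^n\Lambda(M)$ satisfies*

$$
5^{-n}R(M)\le\widehat R\le5^nR(M).
$$

*In particular, the number of regions of a rational arrangement in $\mathbb R^d$, central or affine, can be approximated within a factor $5^d$ in deterministic time polynomial in the input length.*

The algorithm never computes the minimizer of (4.1). That minimizer is needed only for the analysis.

### 4.4 Betti Numbers and Bounded Regions

Let $\sigma_j$ denote the $j$th elementary symmetric polynomial.

**Corollary 4.1.** *For $1\le j\le n$,*

$$
(9e)^{-j}\,\sigma_j(\lambda_1,\dots,\lambda_n)\;\le\;b_j(M)\;\le\;e^{j}\,\sigma_j(\lambda_1,\dots,\lambda_n).
$$

The error here depends on $j$ alone. For free arrangements, the Poincaré polynomial splits exactly into linear factors (Orlik and Terao, 1992). Corollary 4.1 gives an approximate splitting for every complex arrangement.

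Next let $\beta(M)$ be the coefficient of $x$ in $T(x,0)$. It vanishes exactly when the matroid is disconnected (Crapo, 1967). Consider a real affine arrangement whose normals span the ambient space. Its number of bounded regions equals $\beta$ of its homogenization (Zaslavsky, 1975).

**Corollary 4.2.** *If the matroid of $M$ is connected, then*

$$
18^{-n}\Lambda(M)\le\beta(M)\le e^n\Lambda(M).
$$

*Hence the number of bounded regions of a rational affine arrangement in $\mathbb R^d$ can be approximated within a factor $7^d$ in deterministic polynomial time.*

## 5. Examples and Sharpness

The following families have explicit profiles. Here $\ell\ge2$ is an integer, and the lines in the second and fourth rows are as independent as possible.

| Configuration | Profile | $\mu$ |
|---|---|---|
| $\ell n+1$ points in general position | $\ell$, repeated $n$ times | $\binom{\ell n}{n}$ |
| $n$ lines through a common point of $E$, each with $\ell+1$ points | $\ell$, repeated $n$ times | $\ell^n$ |
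| Complete graph $K_{n+2}$ | $(n+3)/2$, repeated $n$ times | $(n+1)!$ |
| $s$ skew lines with $\ell$ points each | $\ell-1$ repeated $s$ times, then $1$ repeated $s-1$ times | $(\ell-1)^s$ |

In the first row, $(\mu/\Lambda)^{1/n}\to e$ as $\ell,n\to\infty$. The constant $e$ in Theorem 1 is therefore optimal. The first two rows have the same profile but exponentially different counts, so no function of the profile can have subexponential error.

In the third row, $(\mu/\Lambda)^{1/n}\to2/e$. The best base in the lower bound thus lies between $1/9$ and $2/e$. In the fourth row, there are $\binom{\ell}{2}^s$ bases and $(2\ell)^s$ regions. The profile captures this difference.

Finally, the full projective space of dimension $n$ over $\mathbb F_q$ is balanced. It has $\Lambda\ge(q^n/n)^n$ and $\mu=q^{n(n+1)/2}$. The lower bound therefore fails in every positive characteristic.

## 6. Concluding Remarks

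One list of $n$ densities determines the regions, bounded regions, and Betti numbers of an arrangement up to simply exponential factors. The list depends only on ranks and is computable in polynomial time.

We do not obtain a $(1+\varepsilon)$-approximation, and Section 5 shows that this would require information beyond the profile. We also leave open the optimal constant in the lower bound, and whether a different method gives a simply exponential approximation for all matroids.

## Appendix A: Proofs of Main Results

We first record how collapsing acts on the partition problem.

**Lemma A.1.** *If $W$ is a flat of dimension $j\ge1$, then*

$$
\phi_{M_W}(t)+j=\min\{c_t(\mathcal P):W\text{ lies in one block of }\mathcal P\}.
$$

*Proof.* The partitions on the right correspond to the partitions of $M_W$. Under projection, the block containing $W$ loses exactly $j$ dimensions, and no block gains dimension. This proves "$\le$".

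For the converse, take an optimal partition of $M_W$ with the fewest blocks. Suppose that a block $S$ spans $*$ without containing it, and let $S_*$ be the block containing $*$. Then $\dim(S\cup S_*)\le\dim S+\dim S_*$. Merging the two blocks does not increase the cost, which is a contradiction. By (P2), every block other than $S_*$ therefore keeps its dimension when lifted to $M$. By (P1), lifting increases the cost by exactly $j$. ∎

**Proof of Proposition 3.1.** Let $W$ be a densest flat, with density $\lambda$ and dimension $j$. Every nonempty $A\subseteq E$ satisfies

$$
|A|-1\le\lambda\dim A. \tag{A.1}
$$

*Step 1. The range $t\le1/\lambda$.* By (A.1), every partition costs at least $t(m-1)$. The partition into singletons attains this cost. Hence $\phi_M(t)=t(m-1)$.

*Step 2. The range $t\ge1/\lambda$.* Let $S_1,\dots,S_J$ be the blocks of a partition that meet $W$. Adding their spans to $\langle W\rangle$ one at a time gives

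$$
\dim\bigcup_iS_i\le j+\sum_i\bigl[\dim S_i-\dim(S_i\cap W)\bigr].
$$

By (A.1),

$$
\sum_i\dim(S_i\cap W)\ge\frac{|W|-J}{\lambda}=j-\frac{J-1}{\lambda}.
$$

Merging these blocks therefore adds at most $(J-1)/\lambda$ to the total dimension, and it saves $t(J-1)$. So some optimal partition has $W$ inside one block. Lemma A.1 gives $\phi_M(t)=j+\phi_{M_W}(t)$.

*Step 3. Induction.* The collapse has $m'=m-j\lambda$ points. Steps 1 and 2 at $t=1/\lambda$ give $\phi_{M_W}(1/\lambda)=(m'-1)/\lambda$. Thus singletons are optimal for $M_W$ at this value of $t$. Comparing with partitions that have one nonsingleton block shows that no flat of $M_W$ has density above $\lambda$. This proves that the profile is nonincreasing.

Step 1 now applies to $M_W$ and gives $\phi_{M_W}(t)=t(m'-1)$ for $t\le1/\lambda$. In both ranges,

$$
\phi_M(t)=j\min\{1,t\lambda\}+\phi_{M_W}(t).
$$

Induction proves (3.1). Equation (3.2) follows from $\int_0^1\min\{1,t\lambda\}\,dt/t=1+\ln\lambda$. ∎

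**Proof of Corollary 3.1.** Lemma A.1 gives $\phi_M(t)-\phi_{M_W}(t)\le j$ for all $t$. On $[0,1/\lambda_1]$, the function $\phi_M$ is linear, the function $\phi_{M_W}$ is concave, and both vanish at zero. Hence

$$
\phi_M(t)-\phi_{M_W}(t)\le j\min\{1,t\lambda_1\}.
$$

Integrating against $dt/t$ and using (3.2) gives

$$
j+\ln\Lambda(M)-\ln\Lambda(M_W)\le j(1+\ln\lambda_1).\qquad∎
$$

**Proof of Lemma 4.1.** *Part (i).* Order $E$ with $W$ first. Order $M_W$ with $*$ first and the remaining points in the same order. Let $A$ be an NBC basis of $M|W$, and let $B\cup\{*\}$ be an NBC basis of $M_W$, where $B\subseteq E\setminus W$. The set $A\cup B$ has $n+1$ elements. We check (2.1).

If $q\notin W$, then $(A\cup B)_{>q}=B_{>q}$. A relation $v_q\in\langle B_{>q}\rangle$ would survive projection and violate (2.1) in $M_W$.

If $q\in W$, then $(A\cup B)_{>q}=A_{>q}\cup B$. Property (P2) gives $\langle B\rangle\cap\langle W\rangle=0$. So $v_q\in\langle A_{>q}\cup B\rangle$ would imply $v_q\in\langle A_{>q}\rangle$, which violates (2.1) in $M|W$.

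Thus $A\cup B$ is an NBC basis of $M$. Distinct pairs $(A,B)$ give distinct bases.

*Part (ii).* Choose an order whose first point $p_0$ minimizes $\mu(M/p)$. Fix $p\ne p_0$. Represent each line through $p$ by its smallest point other than $p$, and order $M/p$ by these representatives.

Let $B$ be the set of representatives of an NBC basis of $M/p$. We claim that $B\cup\{p\}$ is an NBC basis of $M$. Condition (2.1) holds at $p$ because $v_p\notin\langle B\rangle$. Suppose it fails at $q\ne p$, and let $q'\le q$ represent the line through $p$ and $q$. Then

$$
v_{q'}\in\langle B_{>q}\cup\{p\}\rangle\subseteq\langle B_{>q'}\cup\{p\}\rangle,
$$

which violates (2.1) in $M/p$.

Hence at least $\mu(M/p)$ NBC bases of $M$ contain $p$. Each NBC basis has exactly $n$ points other than $p_0$. Therefore

$$
n\,\mu(M)\ge\sum_{p\ne p_0}\mu(M/p)\ge\frac{m-1}{m}\sum_{p\in E}\mu(M/p).\qquad∎
$$

**Proof of Lemma 4.2.** Put $r=n+1$ and $\lambda=(m-1)/n>1$. A flat $F$ of rank $k<r$ satisfies

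$$
\frac{|F|}{k}\le\lambda-\frac{\lambda-1}{k}<\lambda-\frac{\lambda-1}{r}=\frac mr .
$$

So every nonzero proper subspace of dimension $k$ contains fewer than $mk/r$ of the vectors.

*Step 1. Existence.* Since $\Psi$ is invariant under scaling, take a minimizing sequence with $\det Q=1$. Write its eigenvalues as $q_1\ge\dots\ge q_r$. After passing to a subsequence, the orthonormal eigenvectors converge to a basis $f_1,\dots,f_r$.

Let $i(p)$ be the least index with $f_{i(p)}^*v_p\ne0$. For some $\delta>0$, we eventually have $v_p^*Qv_p\ge\delta q_{i(p)}$ for all $p$. Let $N_l$ count the points with $i(p)\le l$. The other points lie in the span of $f_{l+1},\dots,f_r$, so $N_l>ml/r$ for $1\le l<r$. Summation by parts and $\det Q=1$ give

$$
\Psi(Q)\ge m\ln\delta+\sum_{l=1}^{r-1}\Bigl(N_l-\frac{ml}{r}\Bigr)\ln\frac{q_l}{q_{l+1}}.
$$

The left side is bounded above along the sequence, so all eigenvalue ratios are bounded. A subsequence therefore converges to a positive definite minimizer $Q$.

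*Step 2. The first-order condition.* Put $u_p=Q^{1/2}v_p/\|Q^{1/2}v_p\|$. For Hermitian $X$, differentiate $\Psi(Q^{1/2}e^{sX}Q^{1/2})$ at $s=0$. The derivative vanishes for every $X$, which gives

$$
\sum_pu_pu_p^*=\frac mrI,\qquad\text{and hence}\qquad\sum_{p,q}|u_p^*u_q|^2=\frac{m^2}{r}.
$$

*Step 3. Counting incidences.* For a line $L$, the positive semidefinite matrix $\sum_{p\in L}u_pu_p^*$ has rank two and trace $|L|$. The trace of its square is at least $|L|^2/2$. Each ordered pair of distinct points lies on exactly one line, so

$$
\frac{m^2}{r}-m\ge\sum_L\Bigl(\frac{|L|^2}{2}-|L|\Bigr).
$$

Also $\sum_L|L|(|L|-1)=m(m-1)$ and $\sum_L|L|=\sum_pm_p$. Substituting gives

$$
\sum_pm_p\ge m^2\Bigl(1-\frac2r\Bigr)+m,
$$

which is (4.2). ∎

The lower bound also needs a scalar inequality.

**Lemma A.2.** *Let $k\ge2$ be an integer and $\theta_k=\frac{k}{k-1}9^{-1/k}$. If a nonnegative random variable $Y$ satisfies $\mathbb EY\ge\frac{k+1}{k+2}$, then*

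$$
\mathbb E\bigl[Y^k\mathbf 1\{Y\ge\theta_k\}\bigr]\ge\tfrac19 .
$$

*Proof.* Put $y_0=k\theta_k/(k-1)$. The tangent to $y^k$ at $y_0$ is $ky_0^{k-1}(y-\theta_k)$. It lies below $y^k\mathbf 1\{y\ge\theta_k\}$ for all $y\ge0$. The expectation is therefore at least $A_k/9$, where

$$
A_k=k\Bigl(\frac{k}{k-1}\Bigr)^{2k-2}\Bigl(\frac{k+1}{k+2}\,9^{1/k}-\frac{k}{k-1}\Bigr).
$$

We have $A_2=2$. Since $9^{1/3}>2$, we also have $A_3>3\cdot\frac{81}{16}\cdot\frac1{10}>1$.

For $k\ge4$, put $s=\ln9>2.19$ and use $9^{1/k}\ge1+s/k+s^2/(2k^2)$. Since $k(k+2)/(k^2-1)\le8/5$,

$$
k\Bigl(9^{1/k}-\frac{k(k+2)}{k^2-1}\Bigr)\ge s-2+\frac1k\Bigl(\frac{s^2}{2}-\frac{k(k+2)}{k^2-1}\Bigr)\ge0.19\Bigl(1+\frac1k\Bigr).
$$

Moreover, $(k/(k-1))^{2k-2}\ge(4/3)^6$ and $(k+1)^2\ge k(k+2)$. Hence $A_k\ge0.19\,(4/3)^6>1$. ∎

**Proof of Theorem 1.** The middle inequality is immediate from the definitions. Step 1 proves the upper bound. Steps 2 and 3 prove the lower bound.

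*Step 1. The upper bound.* Let $W_1,W_2,\dots$ be the flats collapsed in the construction of the profile. Write $n_s$ and $\ell_s$ for the dimension and density of $W_s$, and put $N_s=n_1+\dots+n_s$. After $s$ collapses, the preimages of the remaining points form a partition $\mathcal P_s$ of $E$.

By (P1) and (P2), the preimage of a flat under one collapse is a flat. Its dimension increases by the dimension of the collapsed flat if it contains the collapsed point, and is unchanged otherwise. Applying this repeatedly gives

$$
\sum_{F\in\mathcal P_s}\dim F=N_s. \tag{A.2}
$$

Fix an order on $E$, with first point $p_0$. For $p\ne p_0$, define its *level* as the first $s$ at which $p$ is not the smallest point of its block in $\mathcal P_s$. Exactly $|W_s|-1=n_s\ell_s$ points have level $s$. Give each of them weight $x_p=1/\ell_s$. Then $\sum_{p\ne p_0}x_p=n$.

Let $B$ be an NBC set avoiding $p_0$. Let $F$ be a block of $\mathcal P_s$, with smallest point $f$. The set $(B\cap F)\setminus\{f\}$ is independent, and by (2.1) it does not span $f$. It therefore has at most $\dim F$ elements. By (A.2), $B$ has at most $N_s$ points of level at most $s$.

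List the points of $B$ by increasing level. If the $i$th point has level $s$, then $i\le N_s$, so $\ell_s=\lambda_{N_s}\le\lambda_i$. Consequently $\prod_{p\in B}x_p\ge1/\Lambda(M)$. Summing over $B$ yields

$$
\tfrac12R(M)\le\Lambda(M)\prod_{p\ne p_0}(1+x_p)\le e^n\Lambda(M).
$$

*Step 2. The lower bound when a proper flat is nearly densest.* We use induction on $n$. For $n=1$, we have $\mu=m-1=\Lambda$. Let $n\ge2$, and suppose that some proper flat $W$ of dimension $j\ge1$ satisfies

$$
\Bigl(\frac{\lambda(W)}{\lambda_1}\Bigr)^{j}\ge\frac19. \tag{A.3}
$$

Choose such a flat minimal under inclusion. A smaller flat inside $W$ with higher density would also satisfy (A.3), because $\lambda(W)\le\lambda_1$. Hence $M|W$ is balanced, and $\Lambda(M|W)=\lambda(W)^j$.

Both $M|W$ and $M_W$ have dimension between $1$ and $n-1$. Lemma 4.1(i), the induction hypothesis, and Corollary 3.1 give

$$
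\mu(M)\ge9^{1-j}\lambda(W)^j\cdot9^{1-(n-j)}\frac{\Lambda(M)}{\lambda_1^{\,j}}\ge9^{1-n}\Lambda(M).
$$

*Step 3. The lower bound when all proper flats are sparse.* Suppose that no proper flat satisfies (A.3). Then $M$ is balanced, with density $\lambda=\lambda_1=(m-1)/n$. Every proper flat of dimension $j\ge1$ satisfies

$$
\lambda(W)<9^{-1/j}\lambda. \tag{A.4}
$$

Applying this to a line gives $\lambda>9$, so Lemma 4.2 applies.

Put $k=n-1$ and $y_p=(m_p-1)/(k\lambda)$. Thus $\lambda y_p$ is the density of the whole configuration $M/p$. For uniformly random $p$, inequality (4.2) gives

$$
\mathbb Ey_p\ge\frac{m}{(n+1)\lambda}\ge\frac{k+1}{k+2}. \tag{A.5}
$$

If $k=1$, then $\mu(M/p)=\lambda y_p$. Lemma 4.1(ii) gives $\mu(M)\ge\frac23\lambda^2$, which suffices.

Now let $k\ge2$. A proper flat of $M/p$ of dimension $j-1\ge1$ is the image of a flat $W\ni p$ of dimension $j\le k$. It has at most $|W|-1$ points. By (A.4), its density is less than

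$$
\frac{j}{j-1}\,9^{-1/j}\lambda=\theta_j\lambda.
$$

For real $j\ge2$, the derivative of $\ln\theta_j$ is $\frac{\ln9}{j^2}-\frac{1}{j(j-1)}>0$. Hence $\theta_j\le\theta_k$.

It follows that $M/p$ is balanced whenever $y_p\ge\theta_k$. For such $p$, the induction hypothesis gives $\mu(M/p)\ge9^{1-k}(\lambda y_p)^k$. Combining Lemma 4.1(ii), (A.5), and Lemma A.2,

$$
\mu(M)\ge\lambda\cdot9^{1-k}\lambda^k\,\mathbb E\bigl[y_p^k\mathbf 1\{y_p\ge\theta_k\}\bigr]\ge9^{-k}\lambda^{k+1}=9^{1-n}\Lambda(M).\qquad∎
$$

**Proof of Theorem 2.** We use the polynomial-time algorithm for Dilworth truncation (Schrijver, 2003, Chapter 48). Given a value oracle for a rational submodular function $f$ on $E$, it computes $\min_{\mathcal P}\sum_{S\in\mathcal P}f(S)$ over partitions into nonempty sets. Taking $f(S)=\operatorname{rank}(S)-1+t$ gives $\phi_M(t)+t$.

Each $1/\lambda_i$ has the form $v/u$, with integers $1\le v\le u\le m-1$. Evaluate $\phi_M$ at all these fractions. By (3.1), the function is linear between consecutive ones. For $\ell>1$, its slope drops at $1/\ell$ by $\ell$ times the multiplicity of $\ell$ in the profile. This recovers every entry above one, and the remaining entries equal one.

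The error bound follows from Theorem 1, since $9\cdot\frac{11}{20}<5$ and $\frac{20}{11}e<5$. For rational input, Gaussian elimination supplies the rank oracle. Section 2.1 reduces affine arrangements to central ones. ∎

**Proof of Corollary 4.1.** Project $M$ generically to dimension $j$, obtaining $M'$. The points remain distinct, and each nonempty set $S$ acquires dimension $\min\{\dim S,j\}$.

The NBC bases of $M'$ consist of the first point together with an NBC set of $M$ of size $j$ that avoids it. Hence $\mu(M')=b_j(M)$. Also

$$
\phi_{M'}(t)=\min\{\phi_M(t),j\}.
$$

Indeed, a partition with a block of dimension at least $j$ costs at least $j$ in $M'$, and the one-block partition costs exactly $j$. Every other partition has the same cost in both configurations.

Let $1/u$ be the least $t$ with $\phi_M(t)=j$. Put $z_i=\lambda_i/u$, and let $s$ count the indices with $z_i>1$. Then $\sum_{i>s}z_i=j-s$, and

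$$
\phi_{M'}(t)=\sum_{i\le s}\min\{1,t\lambda_i\}+(j-s)\min\{1,tu\}.
$$

By (3.2), $\Lambda(M')=u^jz_1\cdots z_s$. On one hand,

$$
\sigma_j(z)\le\prod_i(1+z_i)\le2^se^{j-s}z_1\cdots z_s\le e^jz_1\cdots z_s.
$$

On the other hand, $\sigma_{j-s}(z_{s+1},\dots,z_n)\ge1$. To see this, take two fractional coordinates and move them apart with their sum fixed, until one reaches $0$ or $1$. This does not increase the symmetric polynomial. Repeating leads to a zero-one vector with $j-s$ ones, where the value is one. Thus $\sigma_j(z)\ge z_1\cdots z_s$, and

$$
\Lambda(M')\le\sigma_j(\lambda_1,\dots,\lambda_n)\le e^j\Lambda(M').
$$

Theorem 1 applied to $M'$ completes the proof. ∎

**Proof of Corollary 4.2.** The coefficients of $T(x,0)$ are nonnegative, so $\beta\le\mu$. By Theorem 1, it remains to show that

$$
\mu(N)\le2^{r-1}\beta(N) \tag{A.6}
$$

for every connected matroid $N$ of rank $r$ with at least two elements. Bounds of this kind appear in Swartz (2005). We give a short induction on the number of elements, using the series and parallel decompositions of Brylawski (1971). Parallel elements are allowed, and in this proof $N/q$ denotes the unsimplified contraction.

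With two elements, $\mu=\beta=1$. Otherwise fix an element $q$. Both invariants equal the sum of their values on $N\setminus q$ and $N/q$. If both minors are connected, (A.6) follows by induction.

If $N/q$ is disconnected, then $N$ is the parallel connection of two smaller connected matroids. Both $\mu$ and $\beta$ are multiplicative under parallel connection, and $r-1$ is additive. So (A.6) again follows.

If $N\setminus q$ is disconnected, then $N/q$ is connected and $\beta(N/q)=\beta(N)$. Moreover, $N$ is the series connection at $q$ of smaller connected matroids $N_1,N_2$. Their ranks sum to $r$, and

$$
\beta(N)=\beta(N_1)\beta(N_2),\qquad N\setminus q=(N_1\setminus q)\oplus(N_2\setminus q).
$$

Since $\mu(N_i\setminus q)\le\mu(N_i)$, induction gives

$$
\mu(N)\le\mu(N/q)+\mu(N_1)\mu(N_2)\le2^{r-2}\beta(N)+2^{r-2}\beta(N).
$$

This proves (A.6).

For the algorithm, return zero if the normals of the affine arrangement do not span $\mathbb R^d$ or if the homogenized matroid is disconnected. Both conditions can be tested in polynomial time. Otherwise return $c^n\Lambda(M)$, with a fixed rational $c$ between $e/7$ and $7/18$. Such a $c$ exists because $18e<49$. ∎
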